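# Convex projective Gromov–Thurston branched covers and infinitely many quasi-isometry types

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct strictly convex projective structures on all dihedral Gromov–Thurston manifolds with at least six pieces and acute corners. These include cyclic branched covers of every degree. We also allow branching along orthogonally intersecting submanifolds. As a result, in every dimension $n\ge4$, closed strictly convex projective $n$-manifolds have fundamental groups in infinitely many quasi-isometry classes. The manifolds that show this also carry Riemannian metrics of negative curvature.

## 1. Introduction

An open set $\Omega\subset\mathbb{RP}^n$ is *properly convex* if it is bounded and convex in some affine chart. It is *strictly convex* if, in addition, $\partial\Omega$ contains no segment. The same terms apply to a manifold $\Omega/\Gamma$ with $\Gamma<\mathrm{PGL}_{n+1}(\mathbb R)$.

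Gromov and Thurston [GT] constructed closed hyperbolic $n$-manifolds $M$ with an isometric action of the dihedral group $D_m$ of order $2m$. A fundamental domain $O$ is bounded by two totally geodesic walls, which meet at angle $\pi/m$ along a submanifold $V$ of codimension two. Gluing $2k$ copies of $O$ cyclically gives the *Gromov–Thurston manifold* $M_k$, with cone angle $2\pi k/m$ along $V$. Thus $M_m=M$, and $M_{dm}$ is a $d$-fold cyclic branched cover of $M$.

### Previous results

- Kapovich [K] proved that $M_{m-1}$ is convex projective when $m\ge8$ is divisible by $4$ and the action extends to $D_{2m}$. He deduces strict convexity when the manifold is negatively curved. He mentions $M_{m+1}$ but does not treat it. His theorem gives, for each $n\ge4$, closed strictly convex manifolds with no hyperbolic metric. Benoist [B2] independently found such examples for $n=4$.
- For $k>m$, Monclair, Schlenker and Tholozan [MST] constructed anti-de Sitter structures on $M_k\times\mathbb R$. These give representations in $\mathrm O(n,2)$, one dimension higher than a projective structure on $M_k$ would.
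- Blayac and Viaggi [BV] used similar pieces to construct closed properly convex manifolds that are *not* strictly convex. They obtain infinitely many commensurability classes for $n\ge5$.
- Sisto and Viaggi [SV] distinguish homotopy types of Gromov–Thurston manifolds. They note that the quasi-isometry classification is poorly understood.
- Ma [Ma] constructed closed aspherical $4$-manifolds whose fundamental groups are hyperbolic, have boundary $S^3$, and lie in infinitely many quasi-isometry classes. His theorem concerns dimension four and provides neither negatively curved Riemannian metrics nor projective structures.

### New results

**Theorem A.** *For all $m\ge3$ and $k\ge3$, the manifold $M_k$ admits a strictly convex projective structure.*

No divisibility condition, extra symmetry or large collar around $V$ is needed, and the cone angle can be arbitrarily large.

Write $\operatorname{Cdim}$ for conformal dimension, whose definition is recalled in §9.

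**Theorem B.** *For every $n\ge4$ there are closed connected $n$-manifolds $X_k$, $k\ge3$, such that:*

1. *$X_3$ is hyperbolic, and $X_{3d}$ is a $(\mathbb Z/d)^2$-cover of $X_3$, branched along two orthogonal totally geodesic submanifolds of codimension two (possibly disconnected);*
2. *each $X_k$ admits a strictly convex projective structure;*
3. *each $X_k$ admits a smooth structure and a Riemannian metric of negative sectional curvature;*
4. *for $k\ge6$,*
$$\operatorname{Cdim}\partial\pi_1(X_k)\ \ge\ 1+\frac{\log(\lfloor k/2\rfloor-1)}{\operatorname{arccosh}4}.$$

**Corollary.** *For every $n\ge4$, the strictly convex domains in $\mathbb{RP}^n$ that cover closed manifolds, with their Hilbert metrics, fall into infinitely many quasi-isometry classes. So do the fundamental groups of closed negatively curved Riemannian $n$-manifolds.*

To my knowledge, both assertions of the corollary are new in every dimension $n\geq 4$. I make no claim about $M_k$ when $\min(k,m)\le2$. I also do not decide whether the manifolds $M_k$ themselves give infinitely many quasi-isometry classes.

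### Method

As in [K], we glue hyperbolic pieces by the projective bending of Johnson and Millson [JM]. The closing condition at a corner becomes a problem about planar polygons; compare the spherical and de Sitter polygons of [MST]. For cone angles above $2\pi$ we solve it with two halves of a discrete logarithmic spiral. The walls then need not continue straight through the corner, as the convexity theorem of [K] requires. We instead adapt the convexity argument for Hessian manifolds due to Koszul [Ko] and Shima–Yagi [SY].

For Theorem B we build an arithmetic piece containing a right-angled decagon whose sides lie in the branch locus. Branching turns this decagon into a Bourdon building of large thickness. The idea of separating quasi-isometry classes by subgroups of large conformal dimension also appears in [CDSS] and [Ma].

## 2. The general gluing theorem

Fix $n\ge2$, $r\ge1$ and $\theta_1,\dots,\theta_r\in(0,\pi/2)$.

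A *chamber of type $(\theta_1,\dots,\theta_r)$* is a compact connected hyperbolic $n$-manifold with corners $O$ whose boundary is a union of nonempty closed sets $W_i^\epsilon$, for $1\le i\le r$ and $\epsilon\in\{0,1\}$. These sets are called *walls*, and they must satisfy the following conditions.

- Near each point $p$, the manifold $O$ is isometric to an intersection of half-spaces of $\mathbb H^n$. There is one half-space for each wall containing $p$, and that wall is the corresponding face.
- The dihedral angle between $W_i^0$ and $W_i^1$ is $\theta_i$. Walls with different indices $i$ are orthogonal wherever they meet.

Given integers $k_i\ge3$, let $G=D_{k_1}\times\dots\times D_{k_r}$, and let $s_i^0,s_i^1$ be the standard generating involutions of $D_{k_i}$. Put $G_p=\langle s_i^\epsilon:p\in W_i^\epsilon\rangle$ and
$$X=(G\times O)/\sim,\qquad (g,p)\sim(gh,p)\quad\text{for }h\in G_p .$$

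**Theorem C.** *The space $X$ is a closed connected manifold and admits a properly convex projective structure. This structure is strictly convex if either*

- *(a) $r=1$, or*
- *(b) $k_i\theta_i\ge\pi$ for every $i$.*

*In case (b), $X$ also admits a smooth structure with a negatively curved Riemannian metric.*

Theorem A is the case $r=1$, $\theta_1=\pi/m$. We prove Theorem C in §§2–7.

### Local models

Use the hyperboloid $\mathbb H^n=\{(v,\sqrt{1+|v|^2}):v\in\mathbb R^n\}$ in $\mathbb R^{n,1}$. An isometric chart sending $p$ to $(0,1)$ identifies $O$, near $p$, with
$$\{(v,\sqrt{1+|v|^2}):v\in K_1\times\dots\times K_r\times E'\}.\tag{1}$$
Here $\mathbb R^n=E_1\oplus\dots\oplus E_r\oplus E'$ is an orthogonal decomposition, and $E_i$ is spanned by the normals to those of $W_i^0,W_i^1$ that contain $p$. The cone $K_i\subset E_i$ is a point, a half-line, or a planar sector of angle $\theta_i$.

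In $X$, two half-lines glue to a line, and $2k_i$ sectors glue to the Euclidean cone $\mathcal C_i$ of angle $2k_i\theta_i$. Hence $X$ is a closed manifold. It is connected because all walls are nonempty.

Let $V_i\subset X$ be the preimage of $W_i^0\cap W_i^1$. Give $X$ its piecewise hyperbolic path metric. The tangent cone at $x\in X$ is
$$\prod_{i\in I}\mathcal C_i\times\mathbb R^{n-2|I|},\qquad I=\{i:x\in V_i\}.\tag{2}$$
A small ball about $x$ is isometric to a ball about the apex of the hyperbolic cone with the same link.

In case (b), the cones (2) are CAT(0). Berestovskii's theorem [BH, II.3.14] says that the cone of curvature $\kappa$ over a link is CAT($\kappa$) exactly when the link is CAT(1). Therefore, **in case (b), $X$ is locally CAT($-1$)**.

## 3. The planar problem

**Lemma 1.** *Let $k\ge3$ and $0<\theta<\pi/2$. There are nonzero vectors $v_j\in\mathbb R^2$, $j\in\mathbb Z/2k$, such that the sectors $\mathbb R_{\ge0}v_j+\mathbb R_{\ge0}v_{j+1}$ have angles in $(0,\pi)$ and tile the plane in cyclic order, and*
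$$(\cos\theta)\,v_j=p_jv_{j+1}+(1-p_j)v_{j-1}\quad\text{for some }p_j\in(0,1).\tag{3}$$

*Proof.* Put $c=\cos\theta$ and $\omega=\pi/k$.

*Case 1: $\theta\le\omega$.* Choose $\delta\in[0,\omega)$ with $\cos\delta=(\cos\omega)/c$. Take unit vectors whose successive angles are alternately $\omega+\delta$ and $\omega-\delta$. (Alternating bending parameters are also used in [BV].) The chord $[v_{j-1},v_{j+1}]$ lies at distance $\cos\omega$ from the origin, and its normal makes angle $\delta$ with $v_j$. It therefore crosses the ray through $v_j$ at $(\cos\omega/\cos\delta)v_j=cv_j$.

*Case 2: $\theta>\omega$.* Choose $\rho>1$ with $(\rho+\rho^{-1})/2=(\cos\omega)/c$. In $\mathbb C=\mathbb R^2$ put $z_j=(\rho e^{\mathrm i\omega})^j$ for $j\in\mathbb Z$. The recurrence $z_{j+1}-2\rho(\cos\omega)z_j+\rho^2z_{j-1}=0$ gives
$$cz_j=\frac{z_{j+1}+\rho^2z_{j-1}}{1+\rho^2}.\tag{4}$$
The vector $\eta=z_1-cz_0$ is not real. Let $\sigma$ be the real-linear involution that fixes the real axis and sends $\eta$ to $-\eta$. Define
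$$v_j=z_j,\qquad v_{-j}=\sigma z_j\qquad(0\le j\le k).$$
This is consistent because $z_0=1$ and $z_k=-\rho^k$ are real. Since $\sigma$ exchanges the upper and lower half-planes, the sectors tile the plane.

For $j\ne0,k$, equation (3) follows from (4). For $j=0$ it holds with $p_0=1/2$, because $v_{\pm1}-cv_0=\pm\eta$. Finally, (4) at $j=0$ gives
$$v_{k-1}-cv_k=-\rho^k(z_{-1}-cz_0)=\rho^{k-2}\eta .$$
Applying $\sigma$ gives $v_{k+1}-cv_k=-\rho^{k-2}\eta$. So (3) holds with $p_k=1/2$. ∎

Define $Q:\mathbb R^2\to\mathbb R$ by
$$Q(av_j+bv_{j+1})=a^2+2ab\cos\theta+b^2\qquad(a,b\ge0).$$
This function is continuous, and on each sector it agrees with a positive definite quadratic form.

**Lemma 2.** *The function $Q$ is $C^1$.*

*Proof.* Let $\ell_+$ and $\ell_-$ be the differentials at $v_j$ of the two adjacent quadratic forms. Then $\ell_\pm(v_j)=2$ and $\ell_\pm(v_{j\pm1})=2\cos\theta$. Applying $\ell_+$ to (3) gives $\ell_+(v_{j-1})=2\cos\theta$, so $\ell_+=\ell_-$. By homogeneity, $dQ$ is continuous along the whole ray and at the origin. ∎

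Index the $2k$ sectors by the elements of $D_k=\langle s^0,s^1\rangle$, so that the sectors $h$ and $hs^\epsilon$ share a ray $\mathbb R_{\ge0}v_j$ with $j\equiv\epsilon\pmod2$.

Let $K$ be a Euclidean sector spanned by unit vectors $\xi_0,\xi_1$ at angle $\theta$. Let $A_h$ be the linear map sending $\xi_0$ and $\xi_1$ to the even-indexed and odd-indexed generators of sector $h$, respectively. Then $Q\circ A_h=|\cdot|^2$ on $K$.

Both $A_h$ and $A_{hs^\epsilon}$ send $\xi_\epsilon$ to the same vector $v_j$. By Lemma 2, both send $\xi_\epsilon^\perp$ to $\ker dQ(v_j)$. They send $K$ to opposite sides of the line $\mathbb Rv_j$. Hence there is $\lambda(h,\epsilon)>0$ such that
$$A_h^{-1}A_{hs^\epsilon}\ \text{ fixes }\xi_\epsilon\text{ and multiplies }\xi_\epsilon^\perp\text{ by }-\lambda(h,\epsilon).\tag{5}$$
In particular, $\lambda(hs^\epsilon,\epsilon)=\lambda(h,\epsilon)^{-1}$.

## 4. The projective atlas

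Apply §3 to each pair $(k_i,\theta_i)$. This gives $Q_i$, $A_{i,h}$ and $\lambda_i$.

Let $[g,p]\in X$, and let $\kappa$ be an isometric chart of $O$ near $p$, with values in the hyperboloid. For $h=(h_1,\dots,h_r)\in gG_p$ and a generator $s=s_i^\epsilon$ of $G_p$, define a linear map $J(h,s)$ of $\mathbb R^{n,1}$. It is the identity on the linear hyperplane spanned by $\kappa(W_i^\epsilon)$, and it multiplies the Lorentz-orthogonal line by $-\lambda_i(h_i,\epsilon)$.

Call a map $f$ from a neighbourhood of $[g,p]$ to $\mathbb R^{n+1}$ *admissible at $[g,p]$* if there are $L_h\in\mathrm{GL}_{n+1}(\mathbb R)$, for $h\in gG_p$, with
$$f([h,x])=L_h\kappa(x)\ \text{ for $x$ near $p$},\qquad L_{hs}=L_hJ(h,s).\tag{6}$$
This notion has three properties.

- It does not depend on $\kappa$, since changing $\kappa$ conjugates all the $J(h,s)$ by one Lorentz transformation.
- A map admissible at a point is admissible at nearby points, where only a subset of the same relations is required.
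- Two maps admissible at a point differ near that point by an element of $\mathrm{GL}_{n+1}(\mathbb R)$, because $L_g$ determines all the $L_h$.

**Lemma 3.** *Each point of $X$ has a neighbourhood with an admissible homeomorphism onto an open subset of a graph*
$$\{(v,z)\in\mathbb R^n\times\mathbb R:\ z=\sqrt{1+\mathcal Q(v)}\}.$$
*Here $\mathcal Q$ is $C^1$, and it agrees with a positive definite quadratic form on each of finitely many convex polyhedral cones covering $\mathbb R^n$.*

*Proof.* Use the chart (1). For $h\in gG_p$ define linear maps $B_{i,h}$ on $E_i$, and functions $\mathcal Q_i$ on their targets, as follows.

If $\dim E_i=2$, identify $K_i$ with the standard sector, with $\xi_\epsilon$ tangent to $W_i^\epsilon$. Put $B_{i,h}=A_{i,h_i}$ and $\mathcal Q_i=Q_i$.

If $\dim E_i=1$ and $p\in W_i^\epsilon$, identify $K_i$ with $[0,\infty)$ and write $\lambda=\lambda_i(g_i,\epsilon)$. Put $B_{i,h}=1$ if $h_i=g_i$, and $B_{i,h}=-\lambda$ otherwise. Let $\mathcal Q_i(x)$ be $x^2$ for $x\ge0$ and $x^2/\lambda^2$ for $x\le0$.

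Let $L_h$ be the direct sum of the $B_{i,h}$ and the identity on $E'\oplus\mathbb R$. Let $\mathcal Q$ be the sum of the $\mathcal Q_i$ and the squared norm on $E'$. The relations in (6) follow from (5) and from $\lambda_i(h_is_i^\epsilon,\epsilon)=\lambda_i(h_i,\epsilon)^{-1}$.

In each factor, the glued copies of $K_i$ map homeomorphically onto the target, and $\mathcal Q_i\circ B_{i,h}=|\cdot|^2$ on $K_i$. Taking the product proves the lemma. ∎

Put $\widehat X=X\times\mathbb R_{>0}$. For $f$ as in Lemma 3, the map $(x,t)\mapsto tf(x)$ is a homeomorphism onto an open subset of $\mathbb R^{n+1}$. These charts have locally linear transition maps, so they make $\widehat X$ an affine manifold. Scaling $t$ acts by affine automorphisms, with compact quotient $X$. In each chart,
$$t=\sqrt{z^2-\mathcal Q(v)}.\tag{7}$$
Thus $t$ is $C^1$.

Let $Y=\widetilde X\times\mathbb R_{>0}$, and let $\operatorname{dev}:Y\to\mathbb R^{n+1}$ be the developing map. It commutes with scaling and is equivariant under a linear holonomy representation of $\pi_1X$.

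## 5. Proper convexity

**Proposition 4.** *The map $\operatorname{dev}$ is a homeomorphism onto an open convex cone that contains no complete affine line.*

*Proof.* Let $\psi=-\log t$. On the cone over a copy of $O$ there are local linear coordinates in which $t^2=-\langle y,y\rangle$. In these coordinates,
$$\operatorname{Hess}\psi(w,w)=\frac{\langle w,w\rangle}{t^2}+\frac{2\langle y,w\rangle^2}{t^4}.$$
For $w=\alpha y+w'$ with $w'\perp y$, this equals $\alpha^2+\langle w',w'\rangle/t^2$. So the Hessian is positive definite and invariant under scaling.

Fix a scaling-invariant Riemannian norm $\|\cdot\|$ on $\widehat X$ and lift it to $Y$. By (7) and compactness of $X$, there are $c_1,c_2>0$ with the following properties.

- For every affine geodesic $\gamma$, the function $\psi\circ\gamma$ is $C^1$ and piecewise smooth, with $(\psi\circ\gamma)''\ge c_1\|\gamma'\|^2$ on each piece. In particular, it is convex.
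- Every tangent vector of norm at most $c_2$ is the initial velocity of an affine geodesic defined on $[0,1]$.

Suppose that an affine geodesic $\gamma:[0,T)\to Y$, with $T<\infty$, does not extend to time $T$. Then $\|\gamma'(s)\|\ge c_2/(T-s)$, so $(\psi\circ\gamma)''\ge c_1c_2^2/(T-s)^2$. Integrating twice gives
$$\psi(\gamma(s))\to+\infty\quad\text{as }s\to T.\tag{8}$$

For $y\in Y$, let $U_y\subset T_yY$ be the domain of the affine exponential map. It is open and star-shaped, and $\operatorname{dev}\circ\exp_y$ is the restriction of an affine isomorphism.

We claim that $U_y$ is convex. Let $a,b\in U_y$, and let $s_0>0$ be the supremum of the $s\in[0,1]$ for which $[sa,sb]\subset U_y$. Let $\mu$ be the maximum of $\psi\circ\exp_y$ on $[0,a]\cup[0,b]$. For $s<s_0$, convexity gives $\psi\circ\exp_y\le\mu$ on $[sa,sb]$. By (8), each geodesic $s\mapsto\exp_y(sw)$ with $w\in[a,b]$ extends to time $s_0$. Thus $[s_0a,s_0b]\subset U_y$. Openness forces $s_0=1$, which proves the claim.

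It follows that being joined by an affine segment is an equivalence relation on $Y$. Its classes are open, so $\exp_y(U_y)=Y$. Hence $\operatorname{dev}$ is injective and has convex image.

Finally, $t$ is concave along affine lines, because it is $C^1$ and $\sqrt{-\langle y,y\rangle}$ is concave on the future cone. A positive concave function on a complete line is constant. This would contradict $(\psi\circ\gamma)''>0$, so the image contains no complete line. ∎

Projectivizing identifies $\widetilde X$ equivariantly with a properly convex domain $\Omega\subset\mathbb{RP}^n$. This proves the first assertion of Theorem C.

## 6. Strict convexity

Benoist [B1] proved that a closed properly convex manifold is strictly convex if and only if its fundamental group is Gromov hyperbolic. This settles case (b), where $X$ is locally CAT($-1$).

Now assume $r=1$ and write $k=k_1$. The cone angle may be less than $2\pi$, so we argue directly. Measure lengths with the Hilbert norm of $\Omega$. Measure planar areas with the Busemann area of the restriction of that norm to the plane.

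**Lemma 5.** *There is $c>0$ such that every compact projective triangle $\Delta\subset\Omega$ satisfies*
$$\operatorname{Area}\Delta\le c\,(1+\operatorname{Length}\partial\Delta).\tag{9}$$

*Proof.* Call a component of the preimage in $\Omega$ of a copy of $O$ a *cell*. Since $O$ is compact and locally convex, its universal cover is a convex subset of $\mathbb H^n$. By (6), each cell is a projective image of this set. So each cell is convex and carries a hyperbolic metric whose geodesics are straight.

By cocompactness, these metrics are uniformly comparable to the Hilbert norm. Also by cocompactness, each unit Hilbert ball meets a bounded number of cells.

By continuity it suffices to treat triangles in general position with respect to the faces of the cells. The cells then cut $\Delta$ into convex polygons. Let $I$ and $B$ be the numbers of interior and boundary vertices of this subdivision. Let $E$ and $F$ be the numbers of edges and polygons. A cell meets each side of $\Delta$ in at most one interval, so
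$$B\le c'(1+\operatorname{Length}\partial\Delta)$$
for a uniform constant $c'$.

Each interior vertex has valence $2k\ge6$, so $2E\ge6I+2B$.

The sides of a polygon with no boundary edge lie alternately over $W_1^0$ and $W_1^1$. Such a polygon therefore has at least four sides. At most $B$ polygons have a boundary edge, and each of them has at least three sides. Hence $2E-B\ge4F-B$. Euler's formula gives
$$1=I+B-E+F\le\frac{E-B}{3}+B-E+\frac E2=\frac{2B}3-\frac E6 .$$
So $E\le4B$.

A convex hyperbolic polygon with $s$ sides has area less than $\pi s$. The total hyperbolic area of the polygons is therefore at most $2\pi E\le8\pi B$, and (9) follows. ∎

Suppose that $\partial\Omega$ contains a segment. We use Benzécri's rescaling argument. Let $P$ be a planar section of $\Omega$ with this segment in its boundary. Choose coordinates so that the cone $\widehat P$ over $P$ lies in $\{z>0\}$, contains $(0,0,1)$, and has closure meeting $\{z=0\}$ in the quadrant $\{x,y\ge0\}$.

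The cones $\operatorname{diag}(1,1,s)\widehat P$ contain the open positive octant. They decrease as $s\to\infty$, and their intersection lies in the closed octant. Let $T$ be the projectivized open octant. The Hilbert norms of the rescaled sections converge monotonically on $T$ to the Hilbert norm of $T$. Hence (9) holds in $T$.

In logarithmic coordinates $T$ is a normed plane, with distance
$$d(x,y)=\tfrac12\log\max_{i,j}\frac{x_iy_j}{x_jy_i}.$$
For $R>2$, the projective triangle with vertices $[e^R:1:1]$, $[1:e^R:1]$ and $[1:1:e^R]$ has perimeter $3R$. It is defined by the inequality $(e^R+2)\min_i x_i\ge x_1+x_2+x_3$. It therefore contains the ball of radius $R/2-1$ about $[1:1:1]$. Its area grows at least quadratically in $R$, contradicting (9).

Thus $\Omega$ is strictly convex. This proves case (a), and with it Theorem A.

## 7. Negative curvature

We now complete Theorem C. Smoothing of branched metrics goes back to [GT]; see also [FS]. The following argument handles the intersections of the $V_i$.

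Assume $a_i:=k_i\theta_i/\pi\ge1$ for all $i$. Identify $\mathcal C_i$ with $\mathbb R^2$ using polar coordinates $(r_i,\vartheta_i)$, with $\vartheta_i\in\mathbb R/2\pi\mathbb Z$. By (1) and (2), $X$ is locally the hypersurface
$$\Phi:=\sum_{i\in I}r_i^2+|y|^2-z^2=-1,$$
and its singular metric $g$ is induced by
$$\sum_{i\in I}(dr_i^2+a_i^2r_i^2\,d\vartheta_i^2)+|dy|^2-dz^2 .$$
These coordinates define a smooth structure on $X$. Indeed, near $V_i$ a change of coordinates acts on the factor $\mathcal C_i$ by a rotation or reflection, and it is smooth on the nonsingular factors.

Near $V_i$ we have $r_i=\sinh\operatorname{dist}(\cdot,V_i)$, and we use this formula to define $r_i$ on all of $X$. Choose a finite cover by small charts as above. Choose $\delta>0$ so that, on each chart, $r_j>\delta$ for all $j\notin I$.

Let $\alpha_i:[0,\infty)\to[1,a_i]$ be smooth and nonincreasing, equal to $a_i$ near $0$ and to $1$ on $[\delta,\infty)$. Put
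$$g'=g+\sum_i\bigl(\alpha_i(r_i)^2-1\bigr)\,dr_i^2 .$$
In each chart, $g'$ is induced by the Lorentzian product metric
$$\bar g=\sum_{i\in I}h_i+|dy|^2-dz^2,\qquad h_i=\alpha_i^2\,dr_i^2+a_i^2r_i^2\,d\vartheta_i^2 .$$
Near $r_i=0$, the metric $h_i$ is $a_i^2$ times the Euclidean metric, so it is smooth. Its curvature is $\alpha_i'/(r_i\alpha_i^3)\le0$. Moreover,
$$\operatorname{Hess}_{h_i}(r_i^2)=2\Bigl(1-\frac{r_i\alpha_i'}{\alpha_i}\Bigr)dr_i^2+2\frac{a_i^2}{\alpha_i^2}r_i^2\,d\vartheta_i^2\ \ge\ 2(dr_i^2+r_i^2\,d\vartheta_i^2).$$

Let $g_0$ be the standard Minkowski metric in these coordinates. Then $\bar g\ge g_0$ and $\operatorname{Hess}_{\bar g}\Phi\ge2g_0$. The form $g_0$ is positive definite on the tangent spaces of $\{\Phi=-1\}$. So this hypersurface is spacelike for $\bar g$, and its second fundamental form $\mathrm{II}$ is definite.

For orthonormal tangent vectors $u,v$, the Gauss equation reads
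$$\sec_{g'}(u,v)=\bar R(u,v,v,u)-\bigl(\mathrm{II}(u,u)\mathrm{II}(v,v)-\mathrm{II}(u,v)^2\bigr).$$
The first term is a sum of nonpositive contributions from the surfaces $(\mathbb R^2,h_i)$. The term in parentheses is positive. Hence $\sec_{g'}<0$, and Theorem C is proved. ∎

## 8. An arithmetic chamber

For each $n\ge4$ we construct a chamber of type $(\pi/3,\pi/3)$.

### 8.1. A finite configuration

Let $\tau=2\cos(\pi/5)=(1+\sqrt5)/2$ and $\mathcal O=\mathbb Z[\tau]$. Write $\mathbb R^{n,1}=\mathbb R^{2,1}\oplus\mathbb R^{n-2}$, and let $\beta_1,\dots,\beta_{n-2}$ be an orthonormal basis of the second summand. For $j\in\mathbb Z/10$ put
$$u_j=\sqrt3\,\bigl(\sqrt2\,\tau\cos\tfrac{\pi j}5,\ \sqrt2\,\tau\sin\tfrac{\pi j}5,\ \tau^{3/2}\bigr)\in\mathbb R^{2,1}.$$
Then $\langle u_j,u_l\rangle=3\tau^2\bigl(2\cos\frac{\pi(j-l)}5-\tau\bigr)$. Therefore
$$\langle u_j,u_j\rangle=3,\qquad\langle u_j,u_{j\pm1}\rangle=0,\qquad\langle u_j,u_l\rangle\le-3\tau^2\ \text{ otherwise}.\tag{10}$$
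It follows that
$$D=\{p\in\mathbb H^n\cap\mathbb R^{2,1}:\langle p,u_j\rangle\le0\text{ for all }j\}$$
is a regular right-angled decagon.

Let $L$ be the free $\mathcal O$-module with basis $u_{-1},u_0,u_1,\beta_1,\dots,\beta_{n-2}$. The vector $u_{j+1}-\tau u_j+u_{j-1}$ does not depend on $j$, so every $u_j$ lies in $L$. The Gram matrix of $L$ is
$$3\begin{pmatrix}1&0&-\tau^2\\0&1&0\\-\tau^2&0&1\end{pmatrix}\oplus I_{n-2}.$$
Galois conjugation replaces $\tau^2$ by $\tau^{-2}$ and makes this matrix positive definite. By the standard compactness theorem for arithmetic groups [BHC], the isometries of $L$ that preserve $\mathbb H^n$ form a cocompact lattice in $\operatorname{Isom}(\mathbb H^n)$.

Let $i(j)\in\{1,2\}$ have the same parity as $j$. Define
$$e_j^\pm=u_j\pm\beta_{i(j)},\qquad b_j=e_j^+-e_j^-=2\beta_{i(j)},\qquad w_j=\tau e_j^++e_j^- .$$
Put $\Psi_j=\{\pm e_j^+,\pm e_j^-,\pm b_j,\pm w_j\}$ and $S=\bigcup_j\Psi_j$. We say that the elements of $\Psi_j$, and the $j$-th side of $D$, belong to *family* $i(j)$.

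Call $\pm e_j^+,\pm e_j^-,\pm b_j$ *roots*; they have squared norm $4$. Call $\pm w_j$ *auxiliary*; these have squared norm $8\tau^2$. The auxiliary vectors serve only to divide the faces of each family into two walls.

In the Euclidean plane spanned by $\Psi_j$, the lines orthogonal to the roots cut out six sectors of angle $\pi/3$. Four of these have one side on $b_j^\perp$. The line $w_j^\perp$ passes through the interiors of exactly the other two.

**Lemma 6.**

1. *If $e,e'$ are roots of different families and $|\langle e,e'\rangle|\le4$, then $e\perp e'$.*
2. *If a root $e$ and a vector $e'\in S$ of the same family satisfy $\langle e,e'\rangle^2\le\langle e,e\rangle\langle e',e'\rangle$, then they lie in a common $\Psi_j$.*
3. *Any two nonproportional elements of $\Psi_j$ form a basis of the $\mathcal O$-module spanned by $\Psi_j$.*

*Proof.* Part 1 follows from (10), since $3\tau^2>4$.

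For part 2, the vectors $\pm2\beta_i$ lie in every $\Psi_j$ of family $i$. For distinct $j,l$ of equal parity, (10) and the formula $w_j=\tau^2u_j+\tau^{-1}\beta_{i(j)}$ give, for all choices of signs,
$$|\langle e_l^\pm,e_j^\pm\rangle|\ge3\tau^2-1>4,\qquad|\langle e_l^\pm,w_j\rangle|\ge3\tau^4-\tau^{-1}>4\sqrt2\,\tau .$$
These inequalities exclude all remaining pairs that do not lie in a common $\Psi_j$.

For part 3, the four vectors have coordinates $(1,0)$, $(0,1)$, $(1,-1)$ and $(\tau,1)$ in the basis $e_j^+,e_j^-$. Their pairwise determinants are $\pm1$, $\pm\tau$ or $\pm\tau^2$, all of which are units. ∎

### 8.2. A periodic arrangement

For a positive integer $N$, let $\widetilde S$ be the set of $x\in L$ for which some $\bar x\in S$ satisfies
$$x\equiv\bar x\pmod{NL},\qquad\langle x,x\rangle=\langle\bar x,\bar x\rangle .$$
Fix a closed ball $\mathcal B\subset\mathbb H^n$ containing $D$ in its interior. The next lemma is a standard congruence argument, in the spirit of Millson and Raghunathan [MR].

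**Lemma 7.** *For all sufficiently large $N$:*

1. *$\bar x$ is determined by $x$, and the hyperplanes $x^\perp$, $x\in\widetilde S$, form a locally finite family in $\mathbb H^n$;*
2. *if $x\in\widetilde S$ and $x^\perp$ meets $\mathcal B$, then $x\in S$;*
3. *if $x,y\in\widetilde S$ are orthogonal to a common point of $\mathbb H^n$, then $\langle x,y\rangle=\langle\bar x,\bar y\rangle$.*

*Proof.* The two real embeddings of $\mathcal O$ embed $L$ discretely in $\mathbb R^{n,1}\times\mathbb R^{n+1}$. Consider the vectors of squared norm $4$ or $8\tau^2$ whose hyperplanes meet a given compact subset of $\mathbb H^n$. They are bounded in the first factor. They are bounded in the second because the conjugate form is definite. So there are finitely many of them, which gives local finiteness.

Apply this to $\mathcal B$, and add $S$ to the resulting finite set. For large $N$, the elements of this set are pairwise incongruent modulo $NL$. This proves parts 1 and 2.

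In part 3, the number $a=\langle x,y\rangle-\langle\bar x,\bar y\rangle$ lies in $N\mathcal O$. Apply the Cauchy–Schwarz inequality in the orthogonal complement of the common point, and also for the conjugate form. It bounds $a$ and its conjugate by a constant depending only on $S$. A nonzero element of $N\mathcal O$ has field norm at least $N^2$ in absolute value. So $a=0$ for large $N$. ∎

Fix such an $N\ge3$. Each $x\in\widetilde S$ inherits from $\bar x$ its family and its status as a root or an auxiliary vector.

Let $\Gamma$ be the group of isometries of $L$ that preserve $\mathbb H^n$ and are congruent to the identity modulo $N$. It is a cocompact lattice, and it is torsion-free by Minkowski's lemma. It preserves $\widetilde S$ and the map $x\mapsto\bar x$.

For $p\in\mathbb H^n$, let $S_p^i$ be the set of vectors of family $i$ in $\widetilde S\cap p^\perp$.

**Lemma 8.** *Roots in $S_p^1$ are orthogonal to roots in $S_p^2$. If $S_p^i$ contains a root $x$, then one of the following holds:*

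- *$S_p^i=\{\pm x\}$;*
- *$S_p^i=\iota(\Psi_j)$ for some $j$ and some linear isometric embedding $\iota$ of $\operatorname{span}\Psi_j$, with $\overline{\iota(e)}=e$ for all $e\in\Psi_j$.*

*Proof.* The first assertion follows from Lemmas 7(3) and 6(1).

On $S_p^i$, the map $y\mapsto\bar y$ preserves inner products. Since $p^\perp$ is positive definite, this map is injective.

Suppose $y\in S_p^i\setminus\{\pm x\}$. By Lemma 6(2), $\bar x$ and $\bar y$ are nonproportional elements of some $\Psi_j$. Let $\iota$ be the linear isometric embedding with $\iota(\bar x)=x$ and $\iota(\bar y)=y$. By Lemma 6(3), each $e\in\Psi_j$ is an $\mathcal O$-linear combination of $\bar x$ and $\bar y$. Hence $\iota(e)\in L$ and $\iota(e)\equiv e\pmod{NL}$. This shows that $\iota(\Psi_j)\subset S_p^i$.

Conversely, let $z\in S_p^i$. Apply Lemma 7(3) to $\iota(e_j^+)$ and $z$, and then Lemma 6(2) to $e_j^+$ and $\bar z$. Since $e_j^+$ lies in no other $\Psi_l$, we get $\bar z\in\Psi_j$. Injectivity gives $z=\iota(\bar z)$. ∎

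### 8.3. The chamber and its walls

Consider the convex polyhedron
$$C_0=\{p\in\mathbb H^n:\langle p,\beta_1\rangle\ge0,\ \langle p,\beta_2\rangle\ge0,\ \langle p,e_j^+\rangle\le0\text{ for all }j\}.$$
It contains $D$. Moving the centre of $D$ slightly in the direction $\beta_1+\beta_2$ gives an interior point. Since $e_j^-=e_j^+-2\beta_{i(j)}$, the interior of $C_0$ meets no root hyperplane of $S$.

By Lemma 7(2), some component of the complement of all root hyperplanes of $\widetilde S$ has closure $C$ that agrees with $C_0$ in the interior of $\mathcal B$.

By Lemma 8, at most two facets of $C$ of each family pass through any point. Facets of the same family meet at angle $\pi/3$, and facets of different families meet orthogonally. It remains to colour the facets by $0$ and $1$ so that facets of the same family that meet have different colours.

Choose $o\in\mathbb H^n$ on no auxiliary hyperplane. Let $F\subset x^\perp$ be a facet of family $i$, where $x$ is a root. Let $F^\circ$ be $F$ with all other facets of family $i$ removed. This set is nonempty and convex. By Lemma 8, $S_p^i=\{\pm x\}$ at each $p\in F^\circ$, so no auxiliary hyperplane of family $i$ meets $F^\circ$. We can therefore define:

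- $\nu(F)$, the number of auxiliary hyperplanes of family $i$ separating $F^\circ$ from $o$;
- $\chi(F)$, equal to $1$ if $\bar x=\pm2\beta_i$ and to $0$ otherwise.

Give $F$ the colour $\chi(F)+\nu(F)\bmod2$.

Suppose that distinct facets $F,F'$ of family $i$ meet at $p$. By Lemma 8, they bound one of the six sectors described in §8.1. Compare $\nu(F)$ and $\nu(F')$ along a short segment crossing this sector near $p$. If the sector has a side on $\iota(b_j)^\perp$, then $\chi(F)\ne\chi(F')$ and $\nu(F)=\nu(F')$. Otherwise $\chi(F)=\chi(F')=0$, and the segment crosses exactly one auxiliary hyperplane of family $i$. In both cases the colours differ.

For $\gamma\in\Gamma$, let $n_i(\gamma)$ be the number, modulo $2$, of auxiliary hyperplanes of family $i$ separating $o$ from $\gamma o$. The arrangement is $\Gamma$-invariant, so $n_i:\Gamma\to\mathbb Z/2$ is a homomorphism. Let $\Lambda$ be the stabilizer of $C$ in $\Gamma'=\ker n_1\cap\ker n_2$. It preserves families and colours.

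The group $\Lambda$ acts freely and cocompactly on $C$. For cocompactness, note that $\Gamma'$ preserves the arrangement, and a compact fundamental set for $\Gamma'$ meets only finitely many translates of $C$.

Thus
$$O=C/\Lambda$$
is a chamber of type $(\pi/3,\pi/3)$. Its wall $W_i^\epsilon$ is the image of the facets of family $i$ and colour $\epsilon$.

Let $\varpi:C\to O$ be the projection. The $j$-th side of $D$ lies in both facets $\beta_{i(j)}^\perp$ and $(e_j^+)^\perp$. Hence **$\varpi$ maps each side of $D$ of family $i$ into $W_i^0\cap W_i^1$.**

## 9. Proof of Theorem B

Let $X_k$ be the manifold of §2 built from this chamber, with $G=D_k\times D_k$. Both cone angles equal $2\pi k/3$, so Theorem C(b) gives assertions 2 and 3.

For $k=3$ both angles are $2\pi$, so $X_3$ is hyperbolic. The natural map $D_{3d}\times D_{3d}\to D_3\times D_3$ has kernel $(\mathbb Z/d)^2$. It induces a cover $X_{3d}\to X_3$ branched along $V_1\cup V_2$. This proves assertion 1.

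For assertion 4, recall that the *conformal dimension* of the boundary of a hyperbolic group is the infimum of the Hausdorff dimensions of metrics quasisymmetric to a visual metric. It is finite and invariant under quasi-isometry, and it cannot decrease under a quasi-isometric embedding [MT]. We use two further results.

- **Bourdon's theorem** [Bo, Théorème 1.1]. For $p\ge5$ and $q\ge3$, let $I_{p,q}$ be the simply connected complex of regular right-angled hyperbolic $p$-gons in which every vertex link is the complete bipartite graph $K_{q,q}$. Then
$$\operatorname{Cdim}\partial I_{p,q}=1+\frac{\log(q-1)}{\operatorname{arccosh}\frac{p-2}2}.$$
- **Local isometric embeddings** [BH, II.4.14]. A locally isometric embedding of a compact connected length space into a compact connected nonpositively curved length space lifts to an isometric embedding of universal covers.

Let $k\ge6$ and $q=\lfloor k/2\rfloor$. Form a complex $Z$ from $\{0,\dots,q-1\}^2\times D$ as follows. Over each side of family $i$, identify points that differ only in the $i$-th index. The sides of $D$ alternate between the two families, so every vertex link of $Z$ is $K_{q,q}$. Thus $\widetilde Z=I_{10,q}$.

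Put $\rho_i=s_i^0s_i^1$ and define
$$f:Z\to X_k,\qquad f(a_1,a_2,p)=\bigl[(\rho_1^{2a_1},\rho_2^{2a_2}),\ \varpi(p)\bigr].$$
This is well defined, because over a side of family $i$ the group $G_{\varpi(p)}$ contains the whole $i$-th factor of $G$.

**Lemma 9.** *The map $f$ is a locally isometric embedding for the piecewise hyperbolic metrics.*

*Proof.* Small balls in both spaces are balls in hyperbolic cones. In a Euclidean or hyperbolic cone, the distance between two points is determined by their radii and their angle, truncated at $\pi$. It therefore suffices to show that $f$ induces isometric embeddings of tangent cones. This is clear at interior points of the decagons.

Along the $j$-th side of $D$, with $i=i(j)$, the sector $K_i$ lies in $\operatorname{span}(u_j,\beta_i)$. The inward normal to the side within $D$ points along $-u_j$, which is a boundary ray of $K_i$.

The element $\rho_i$ rotates $\mathcal C_i$ by $2\pi/3$. So the $q$ copies of this ray used by $f$ lie at angular positions
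$$0,\ \frac{4\pi}3,\ \dots,\ \frac{4\pi(q-1)}3$$
on a circle of length $2\pi k/3\ge4\pi q/3$. Any two of them are more than $\pi$ apart. Their union $T_i$, with its path metric, is therefore isometrically embedded in $\mathcal C_i$.

At an interior point of an edge of family $i$, the tangent map of $f$ is the product inclusion
$$T_i\times\mathbb R\subset\mathcal C_i\times\mathbb R^{n-2}.$$
At a vertex it is the product inclusion
$$T_1\times T_2\times\{0\}\subset\mathcal C_1\times\mathcal C_2\times\mathbb R^{n-4}.$$
Both are isometric embeddings. ∎

Since $X_k$ is locally CAT($-1$), the building $I_{10,q}$ embeds isometrically in $\widetilde X_k$. Hence
$$\operatorname{Cdim}\partial\pi_1(X_k)\ge\operatorname{Cdim}\partial I_{10,q}=1+\frac{\log(q-1)}{\operatorname{arccosh}4}.$$
This proves Theorem B. ∎

*Proof of the Corollary.* The numbers $\operatorname{Cdim}\partial\pi_1(X_k)$ are finite quasi-isometry invariants, and they tend to infinity. So the groups $\pi_1(X_k)$ lie in infinitely many quasi-isometry classes. By the Švarc–Milnor lemma, $\pi_1(X_k)$ is quasi-isometric to the strictly convex domain covering $X_k$, with its Hilbert metric. Assertions 2 and 3 of Theorem B now give both statements. ∎
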